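\documentclass[12pt,reqno]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\renewcommand{\bar}{\overline}

\begin{document}

\title[Sharpness for infections among diffusing particles]{Sharp phase transition for infections carried by diffusing particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two infections with recovery that are carried by a conserved population in $\Z^d$: the contact process on the interchange process, and the Kesten--Sidoravicius infection among independent random walks. In both models we prove that the phase transition in the particle density is sharp, for every $d\ge1$ and all rates: $(i)$ Below the critical density, the probability of surviving until time $t$ is stretched-exponentially small; $(ii)$ Just above it, the survival probability is at least a power of the distance to the critical density. The proof has analogues of the dissipation of traps and the renormalization used in \cite{SS} for a walk on a fast interchange process, but it needs no large parameter.
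\bigskip

\noindent\emph{AMS subject classification}: 60K35, 60K37, 82C22, 82C26.
\end{abstract}

\maketitle

\section{Introduction, model and result}

An infection spreads among particles that diffuse on $\Z^d$ and are neither created nor destroyed. Infected particles recover and can be infected again. We look at two versions of this situation. In the first, the particles are moved by an interchange process and infect their neighbors at a finite rate. In the second, they are independent random walks and infect each other on contact. In both, survival gets easier as the density $p$ of particles grows, and this defines a critical density $p_c$. Does the infection die out quickly at every $p<p_c$, or is there an intermediate phase where it dies out slowly? We prove that there is no such phase.

\smallskip

This property, called sharpness, was proved for independent percolation in \cite{Me,AB} and for the contact process in \cite{BG}. The method of \cite{DRT} extends it to many dependent models. Slowly decaying correlations are a serious obstacle. It has been overcome for level sets of Gaussian fields \cite{DGRS,Mu}, for random interlacements \cite{DGRST}, and for the speed of a one-dimensional walk on the exclusion process \cite{CKR}. A conserved population presents the same obstacle: Its correlations decay like $t^{-d/2}$, and one particle can act on the infection at arbitrarily distant times.

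The results on survival and extinction that we know for our two models concern extreme values of the parameters. For a close variant of the second model, Kesten and Sidoravicius \cite{KS} proved survival when recovery is slow and extinction when it is fast. Baldasso and Stauffer \cite{BS} proved local survival for slow recovery and survival at large density; see \cite{DS} for healthy and infected particles with different speeds. The first model was introduced by Hil\'ario, Ungaretti, Valesin and Vares \cite{HUVV}, who found the limit of its critical curve when the interchange rate tends to infinity. We know of no earlier proof of sharpness for either model, in any dimension.

\smallskip

We borrow the picture of dissipating traps and the squaring of scales from the scheme by which Salvi and Simenhaus \cite{SS}, following \cite{HS}, control a walk on a fast interchange process. They let the environment dissipate its traps, that is, its regions of atypical density. They compare what remains with a slightly biased product law, and they iterate along squared scales at a summable cost. Three other ingredients make our proof work for fixed rates and up to the critical point:
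\begin{itemize}
\item[(i)] The first scale is supplied by extinction itself, and we pass from one scale to the next through a differential inequality;
\item[(ii)] Extinction comes with no rate, so traps cannot be excluded by a union bound. We show instead that resampling a small fraction of the particles destroys them;
\item[(iii)] We show that a given particle has little influence in the long run, because it can exchange its future with any of the particles it meets.
\end{itemize}
In (i) we bound a variance by the product of a derivative and of a quantity that is small when survival is unlikely. This principle comes from \cite{DRT}; see also \cite{V}. Using noise to separate low from high degrees goes back to \cite{KKL}. We do not address the behavior at $p_c$ or local survival above $p_c$, and our exponents are far from optimal.

\subsection{Notation, model and main result}
Fix $d\ge1$ and $\gamma,\lambda\in(0,\infty)$.

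\smallskip
\emph{Model I.} In a configuration $\zeta\in\{0,1,2\}^{\Z^d}$, each site is empty ($0$) or holds a healthy ($1$) or an infected ($2$) particle. The dynamics is built from independent Poisson processes. Each edge \emph{rings} at rate $\gamma$, and then the states of its endpoints are exchanged. Each directed edge $(x,y)$ carries \emph{arrows} at rate $\lambda$; an arrow infects a healthy particle at $y$ if $x$ is infected. Each site carries \emph{recovery marks} at rate $1$, which turn a $2$ into a $1$. Initially the sites are occupied independently with probability $p\in[0,1]$.

\smallskip
\emph{Model II.} Initially the sites hold independent Poisson numbers of particles, with mean $p\in[0,\infty)$. Independently of the others, each particle jumps to each neighbor at rate $\gamma$ and receives recovery marks at rate $1$. A particle sharing a site with an infected one is infected at once. Accordingly, a recovery mark cures a particle only if it is alone.

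\smallskip
In both models $\zeta_t$ is the configuration at time $t$, and $\eta_t(x)$ is the number of particles at $x$. We write $\tau_x\eta:=\eta(x+\cdot)$. Both models are \emph{monotone}: Adding particles, or infecting some, can only enlarge the infected set at later times. They are also \emph{additive}: For given particles, the infection started from a union of sets of sites is the union of the infections started from each set.

At time $0$ we infect exactly the particles at the origin, if any. Let $\theta_t(p)$ be the probability that some particle is infected at time $t$, and set
\[
\theta(p):=\lim_{t\to\infty}\theta_t(p),\qquad p_c:=\sup\{p:\ \theta(p)=0\}.
\]

\begin{theorem}\label{thm:I}
In Model I, for all $d$, $\gamma$ and $\lambda$, the following holds.
\begin{itemize}
\item[(i)] If $p<p_c$, then $\theta_t(p)\le\exp(-t^{1/1000})$ for all $t$ large enough.
\item[(ii)] If $0<p_c<1$, there is $c>0$ such that $\theta(p)\ge c\,(p-p_c)^{1800d}$ for all $p\in(p_c,p_c+c)$.
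\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:II}
In Model II, for all $d$ and $\gamma$, the same two statements hold, with the condition $0<p_c<\infty$ in {\rm(ii)}.
\end{theorem}

\begin{remark}
Let $\lambda_c(p)$ be the critical infection rate of Model I at density $p$. Part (i) applies as soon as $\lambda<\lambda_c(q)$ for some $q>p$. Since $\lambda_c$ is monotone, the decay in (i) holds for all $\lambda<\lambda_c(p)$, except possibly for countably many $p$.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:aux} concerns the environment of Model I. Its main result, Proposition \ref{prop:traps}, rests on a bound for the influence of one particle (Lemma \ref{lem:forget}) and on the instability of traps (Lemma \ref{lem:unstable}). In Section \ref{sec:I} we derive the differential inequality and iterate it to prove Theorem \ref{thm:I}. Section \ref{sec:II} establishes the same inequality for Model II. Two elementary claims are proved in the Appendix.

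\section{Auxiliary results on the environment}\label{sec:aux}

Here we consider Model I on the torus $\T:=(\Z/N\Z)^d$. Fix a compact interval $I\subset(0,1)$. For a large integer $L$ set
\[
\delta:=1/L,\qquad r:=L^{12},\qquad s:=L^{100},\qquad B:=[-s^5,s^5]^d .
\]
We take $N\ge4s^5$, a time $m\ge s$ and a density $p$ with $p,p+\delta\in I$. We assume that, on the torus,
\begin{equation}\label{hyp}
\theta_m(p+\delta)\le L^{-600d}.
\end{equation}

\begin{remark}
The constants $c,C>0$ may change from line to line. They, and the meaning of ``$L$ large'', depend only on $d,\gamma,\lambda$ and $I$.
\end{remark}

Put the \emph{label} $i$ on site $i$ at time $0$, and let the rings move the labels. We call $X^i_t$ the position of label $i$, and $\sigma_i\in\{0,1\}$ the indicator that it carries a particle. Given the rings, $\eta_t$ is a permutation of $\sigma$. We denote by $\zeta_t^{(i)}$ the configuration $\zeta_t$ with the site $X^i_t$ emptied.

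For a function $F$ of $\sigma$, let $D_iF$ be its increment when $\sigma_i$ goes from $0$ to $1$, and let $\|F\|$ be its $L^2$-norm under the product law of density $p$. Let $\sigma'$ be obtained from $\sigma$ by resampling each coordinate from the Bernoulli($p$) law, independently with probability $\delta$. Set $TF(\sigma):=\E[F(\sigma')\,|\,\sigma]$.

The Markov operator $T$ is self-adjoint, commutes with permutations of the coordinates, and satisfies $D_iT=(1-\delta)TD_i$. It multiplies the component $F_k$ of degree $k$ of $F$ by $(1-\delta)^k$, and $\sum_kk\|F_k\|^2=p(1-p)\sum_i\|D_iF\|^2$; see \cite[Chapter 8]{OD}. Therefore
\begin{equation}\label{high}
\|F\|^2\le\|T^2F\|^2+C\delta\sum_i\|D_iF\|^2 .
\end{equation}
Moreover, for any function $G$ and any function $\Psi>0$,
\begin{equation}\label{schur}
\|TG\|^2\le\E[G\cdot TG]\le\E\big[G^2\,T\Psi/\Psi\big].
\end{equation}
The second inequality is the Schur test. It holds because $(\sigma,\sigma')$ is exchangeable and $2G(\sigma)G(\sigma')\le G(\sigma)^2\frac{\Psi(\sigma')}{\Psi(\sigma)}+G(\sigma')^2\frac{\Psi(\sigma)}{\Psi(\sigma')}$.

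\smallskip
Given the initial occupation numbers $\eta$, we introduce two survival probabilities. The first, $h(\eta)$, is that of surviving until time $2m$ when only the particle at the origin, if any, is infected. The second, $u(\eta)$, is that of surviving until time $m$ when exactly the particles in $B$ are infected. Let $P_s$ be the semigroup of $(\eta_t)$ at time $s$, and let $U:=TP_su$.

\begin{definition}
We call $\eta$ \emph{good} if $U(\eta)\le2L^{-15}$, and a \emph{trap} otherwise.
\end{definition}

The next proposition says that, after a little noise, we may argue as if $h$ were uniformly small. This is so even for functions $G$ that live entirely on traps.

\begin{proposition}\label{prop:traps}
Assume \eqref{hyp}. If $0\le G\le h$, then $\|T^2G\|^2\le CL^{-13}\,\E[G]$.
\end{proposition}

We deduce it in Subsection \ref{sub:prop} from the following two lemmas.

\begin{lemma}\label{lem:forget}
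Let the $\sigma_i$ be independent, with arbitrary means in $[b,1-b]$, where $b>0$. Start the process from a configuration that is an increasing function of $\sigma$ and has occupation numbers $\sigma$. Then, for every increasing function $\Phi$ with values in $[0,1]$, every label $i$ and every integer $1\le\ell\le s$,
\[
\E\big[\Phi(\zeta_\ell)-\Phi(\zeta_\ell^{(i)})\big]\le C\,b^{-3/2}\ell^{-1/4}.
\]
\end{lemma}

\begin{lemma}\label{lem:unstable}
Assume \eqref{hyp}. There is a function $\Psi>0$ such that $T\Psi\le e^{-L}\Psi$ on the set of traps.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:forget}}
Write $\omega$ for the collection of rings, arrows and marks. Set $F:=\Phi(\zeta_\ell)$ and $A_j:=\Phi(\zeta_\ell)-\Phi(\zeta_\ell^{(j)})$. Removing a particle at time $0$ gives a smaller configuration than removing it at time $\ell$, so $0\le A_j\le\sigma_jD_jF$. Let $\pi_j$ be the mean of $\sigma_j$. For weights $a_j\ge0$ that depend only on $\omega$, the Cauchy--Schwarz inequality gives
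\begin{equation}\label{spread}
\E\Big[\sum_ja_jA_j\,\Big|\,\omega\Big]\le\E\Big[F\sum_ja_j\frac{\sigma_j-\pi_j}{\pi_j(1-\pi_j)}\,\Big|\,\omega\Big]\le\Big(\frac2b\sum_ja_j^2\Big)^{1/2}.
\end{equation}
We now show that $A_i$ is dominated by such a weighted sum.

For $k=0,\dots,\ell-1$, let $x=X^i_k$ and $y=x+e_1$, where $e_1$ is the first unit vector. Let $j(k)$ be the label at $y$ at time $k$. Let $Q_k$ be the event that
\begin{itemize}
\item during $[k,k+1]$, no arrow points at $x$ or $y$, and no edge touching $x$ or $y$ rings, except possibly $\{x,y\}$;
\item during $[k,k+\frac12]$, the edge $\{x,y\}$ does not ring, and both $x$ and $y$ receive a recovery mark.
\end{itemize}
Given the past up to time $k$, the event $Q_k$ has a constant probability $c_0>0$.

Suppose that $Q_k$ occurs and $\sigma_i=\sigma_{j(k)}=1$. Then $x$ and $y$ hold healthy particles throughout $[k+\frac12,k+1]$. The number of rings of $\{x,y\}$ in this interval has therefore no effect on $\zeta_\ell$. Changing its parity exchanges the final positions of the labels $i$ and $j(k)$, hence the values of $A_i$ and $A_{j(k)}$. Given everything else, this number is Poisson with mean $\gamma/2$, and the probabilities of the two parities have ratio $\coth(\gamma/2)$. Since $A_i=0$ when $\sigma_i=0$, we obtain
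\begin{equation}\label{exchange}
\E\big[A_i\,\1_{Q_k}\sigma_{j(k)}\big]\le\coth(\gamma/2)\,\E\big[A_{j(k)}\1_{Q_k}\big].
\end{equation}

\begin{claim}\label{cl:meet}
$\P\big(j(k)=j(k')\big)\le C(1+|k-k'|)^{-1/2}$.
\end{claim}

The claim is proved in Subsection \ref{app:meet}. Let $a_j$ be the number of $k$ such that $Q_k$ occurs and $j(k)=j$, and let $\cN:=\sum_ja_j\sigma_j$. The claim gives $\E[\sum_ja_j^2]\le C\ell^{3/2}$. Summing \eqref{exchange} over $k$ and using \eqref{spread}, we get $\E[A_i\cN]\le Cb^{-1/2}\ell^{3/4}$.

Finally, $\sum_ja_j$ is binomial with parameters $\ell$ and $c_0$. Given $\omega$, the variable $\cN$ has mean at least $b\sum_ja_j$ and variance at most $\sum_ja_j^2$. As $0\le A_i\le1$,
\[
bc_0\ell\,\E[A_i]\le\E[A_i\cN]+\E\big|\cN-\E[\cN\,|\,\omega]\big|+\E\Big|\sum_ja_j-c_0\ell\Big|\le Cb^{-1/2}\ell^{3/4}.
\]
This proves the lemma.

\subsection{Proof of Lemma \ref{lem:unstable}}\label{sub:unstable}
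Given $\sigma$, the coordinates of $\sigma'$ are independent, with means in $[c\delta,1-c\delta]$. Apply Lemma \ref{lem:forget} to $\sigma'$, with no infected particle, $\Phi=u$ and $\ell=s$. Its left-hand side equals $\P(\sigma_i'=1\,|\,\sigma)\,TD_iP_su$. Since $D_iU=(1-\delta)TD_iP_su$ does not depend on $\sigma_i$, we may take $\sigma_i=1$. We obtain, for all $\sigma$,
\begin{equation}\label{DU}
0\le D_iU\le CL^{-23}.
\end{equation}

Define $T_+$ like $T$, but resampling from the Bernoulli($p+\delta$) law. Let $u_+$ be the mean of $U$ under the product law of density $p+\delta$. The noise $T$ lowers this density, $P_s$ preserves it, and $u$ is increasing. So additivity and \eqref{hyp} give
\[
u_+\le|B|\,\theta_m(p+\delta)\le L^{-15}.
\]
The series $U_*:=\sum_{k\ge0}(T_+^kU-u_+)$ converges geometrically. By \eqref{DU} and the identity $D_iT_+=(1-\delta)T_+D_i$, it satisfies
\begin{equation}\label{Ustar}
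0\le D_iU_*\le CL^{-22},\qquad T_+U_*=U_*-(U-u_+).
\end{equation}

\begin{claim}\label{cl:exp}
Let $F$ be a function of finitely many independent Bernoulli variables with means $\pi_i$, and suppose that $0\le D_iF\le z\le1$ for all $i$. Let $\E^+$ be the expectation for means $\pi_i^+\in[(1+z)\pi_i,1]$. Then $\E[e^F]\le\exp(\E^+[F])$.
\end{claim}

The proof is in Subsection \ref{app:exp}. The means under $T_+$ exceed those under $T$ by $\delta^2$. We may thus apply the claim with $z=\delta^2$ to $F=\beta U_*$, where $\beta:=cL^{20}$ and $c$ is small. For $\Psi:=e^{\beta U_*}$ it yields
\[
T\Psi\le\exp(\beta T_+U_*)=e^{-\beta(U-u_+)}\,\Psi .
\]
On a trap, $\beta(U-u_+)\ge cL^5\ge L$. This proves the lemma.

\subsection{Proof of Proposition \ref{prop:traps}}\label{sub:prop}
Say that a directed edge is \emph{used} when it rings or carries an arrow. For the infection to leave $B$ by time $s$, the edges of some self-avoiding path of length $R=s^5$ from the origin must be used in increasing order of time. If each edge is used at rate at most $K$, this has probability at most
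\begin{equation}\label{speed}
(2dKs)^R/R!\,.
\end{equation}
Here $K=\gamma+\lambda$, so \eqref{speed} is at most $e^{-s}$. Since $2m-s\ge m$, the Markov property gives $h\le e^{-s}+P_su$. Hence $TG\le e^{-s}+U$.

Write $TG=G_1+G_2$, with $G_1$ supported on good configurations and $G_2$ on traps. Then $G_1\le3L^{-15}$ and $G_2\le1$. By \eqref{schur} and Lemma \ref{lem:unstable},
\[
\|T^2G\|^2\le2\|G_1\|^2+2e^{-L}\|G_2\|^2\le(6L^{-15}+2e^{-L})\,\E[G].
\]
This proves the proposition.

\section{Proof of Theorem \ref{thm:I}}\label{sec:I}

Both parts of the theorem follow from a single criterion for the process on $\Z^d$, which we prove in Subsection \ref{sub:end}.

\begin{proposition}\label{prop:criterion}
Let $L$ be large and $[q-2L^{-1/3},q]\subset I$. If $\theta(q)<L^{-600d}$, then $\theta_t(q-2L^{-1/3})\le\exp(-t^{1/1000})$ for all $t$ large enough.
\end{proposition}

Indeed, if $0<p<p_c$, take $q\in(p,p_c)$, $I=[p,q]$ and $L$ large. Then $\theta(q)=0$, and (i) follows by monotonicity. For (ii), let $I$ be a neighborhood of $p_c$, let $q>p_c$ be close to $p_c$, and set $L:=\lceil27(q-p_c)^{-3}\rceil$. Then $q-2L^{-1/3}>p_c$, so the conclusion of the proposition fails. Hence $\theta(q)\ge L^{-600d}$.

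\subsection{Outline of the proof}
We follow the conditional probability of survival as time goes on, and we show that its variance is at most $C/L$ times its derivative in $p$, up to a negligible term. By \eqref{high}, we may apply the noise first. Each jump of this martingale is then charged to one particle. The influence of that particle has a short-term part, handled by Proposition \ref{prop:traps}, and a long-term part, handled by Lemma \ref{lem:forget}. The resulting inequality improves \eqref{hyp} so much, at a slightly smaller density, that we can start again with $L^2$ in place of $L$.

\subsection{The differential inequality}

\begin{proposition}\label{prop:diff}
In the setting of Section \ref{sec:aux}, assume \eqref{hyp}. Then, for all $n\ge3m$,
\[
\frac{\theta_n(p)}{\theta_{n-3m}(p)}\le\frac CL\Big(1+\frac{\theta_n'(p)}{\theta_n(p)}\Big).
\]
\end{proposition}

\begin{proof}
Set $t:=n-3m$. Let $V_v(\zeta)$ be the probability of surviving until time $n$ from the configuration $\zeta$ at time $v$. It is increasing in $\zeta$ and does not depend on $p$. Define
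\[
M_v:=V_v(\zeta_v),\qquad W^i_v:=V_v(\zeta_v)-V_v(\zeta_v^{(i)}).
\]
These are functions of $\sigma$ and of the rings, arrows and marks up to time $v$. We call $\cF_v$ the $\sigma$-field generated by these variables. A bar denotes the action of $T^2$ on $\sigma$, as in $\bar M_v:=T^2M_v$. For each fixed $\sigma$, $M$ is a martingale, and hence so is $\bar M$.

Let $e$ be a possible ring, arrow or mark, with rate $c_e$. We denote by $\nabla_eY_v$ the jump that a process $Y$ would make if $e$ occurred at time $v$, and we set $\langle Y\rangle_t:=\int_0^t\sum_ec_e(\nabla_eY_v)^2\,dv$.

\smallskip
\emph{Step 1: the influence of one particle.} The process $\zeta^{(i)}$ follows the rules of Model I, with one exception: When label $i$ is infected in $\zeta$, arrows from its site still infect its neighbors. Hence $W^i_v+\int_0^vK^i_{v'}\,dv'$ is a martingale for each fixed $\sigma$, where
\[
K^i_v:=\lambda\sum_{y\sim X^i_v}\1_{\{\zeta_v(X^i_v)=2,\ \zeta_v(y)=1\}}\Big(V_v(\zeta_v^{(i)}\text{ with $y$ infected})-V_v(\zeta_v^{(i)})\Big).
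\]
Both $W^i$ and $K^i$ are nonnegative, and $W^i_0=\sigma_iD_iM_0$. Using Russo's formula for the equality, we get
\begin{equation}\label{budget}
\E[W^i_t]\le\E[W^i_0],\qquad\int_0^n\E[K^i_v]\,dv\le\E[W^i_0],\qquad\sum_i\E[W^i_0]=p\,\theta_n'.
\end{equation}
For $v\le n-2m$, additivity and monotonicity bound the term of index $y$ in the sum defining $K^i_v$ by $h(\tau_y\eta_v)$. Given the rings, $\tau_y\eta_v$ is a permutation of $\sigma$. So Proposition \ref{prop:traps} gives
\begin{equation}\label{Ksmall}
\E\big[(\bar K{}^i_v)^2\big]\le CL^{-13}\,\E[K^i_v]\qquad\text{for }v\le t+r.
\end{equation}
Next, fix the rings, arrows and marks up to time $v\le t$. Then $\zeta_v$ is an increasing function of $\sigma$. We apply Lemma \ref{lem:forget} from time $v$ to the resampled version of $\sigma$, with $\Phi=V_{v+r}$, $b=c\delta$ and $\ell=r$. This gives the uniform bound
\begin{equation}\label{Wsmall}
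\E\big[\bar W{}^i_{v+r}\,\big|\,\cF_v\big]\le C/L .
\end{equation}

\emph{Step 2: an energy estimate.} We claim that
\begin{equation}\label{energy}
\E\langle\bar W{}^i\rangle_t\le\frac CL\,\E[W^i_0].
\end{equation}
We drop the index $i$. Since $\bar W+\int\bar K$ is a martingale, It\^o's formula gives
\begin{equation}\label{ito}
\E\langle\bar W\rangle_t\le\E\big[(\bar W_t)^2\big]+2\int_0^t\E\big[\bar W_v\bar K_v\big]dv .
\end{equation}
The martingale property and \eqref{Wsmall} also give, for $v\le t$,
\[
\bar W_v\le\frac CL+R_v,\qquad\text{where }R_v:=\int_v^{v+r}\E\big[\bar K_{v'}\,\big|\,\cF_v\big]dv'.
\]
By the inequalities of Jensen and Cauchy--Schwarz, both $\E[R_t^2]$ and $\int_0^t\E[R_v\bar K_v]\,dv$ are at most
\[
r\int_0^{t+r}\E\big[(\bar K_v)^2\big]dv\le\frac CL\,\E[W_0],
\]
where we used \eqref{Ksmall}, \eqref{budget} and $r=L^{12}$. Together with \eqref{budget}, this bounds the integral in \eqref{ito}. For the other term, note that $(\bar W_t)^2\le\frac CL\bar W_t+\bar W_tR_t$. Hence $(\bar W_t)^2\le\frac{2C}L\bar W_t+R_t^2$, and \eqref{energy} follows.

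\smallskip
\emph{Step 3: each jump is charged to a particle.} We claim that
\begin{equation}\label{charge}
\E\langle\bar M\rangle_t\le C\sum_i\E\langle\bar W{}^i\rangle_t .
\end{equation}
Let $e$ be a recovery mark at the site of label $i$, or an arrow pointing at that site. It leaves $\zeta^{(i)}$ unchanged. So $\nabla_eM=\nabla_eW^i$ for every $\sigma$, and $\nabla_e\bar M=\nabla_e\bar W{}^i$.

Now let $e$ be a ring of the edge between the labels $i$ and $j$. If $\sigma_j=0$, it leaves $\zeta^{(i)}$ unchanged, and likewise with $i$ and $j$ exchanged. Therefore
\begin{equation}\label{ring}
\nabla_eM=(1-\sigma_j)\nabla_eW^i+(1-\sigma_i)\nabla_eW^j+\sigma_i\sigma_j\nabla_eM .
\end{equation}
The operator $T^2$ is a tensor product. Its factor at $j$ has norm $1$, and the inverse of this factor has norm $(1-\delta)^{-2}\le4$. Thus $\|T^2((1-\sigma_j)F)\|\le4\|T^2F\|$ for every $F$, which takes care of the first two terms of \eqref{ring}.

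The last term vanishes unless one particle is infected and the other is healthy. In that case, the result of the ring lies between the result of curing the first particle and the result of infecting the second. So $|\sigma_i\sigma_j\nabla_eM|\le\sum_{e'}|\nabla_{e'}M|$, where $e'$ runs over the two marks and the two arrows of that edge. The sign of $\nabla_{e'}M$ does not depend on $\sigma$. Consequently
\[
\big|T^2(\sigma_i\sigma_j\nabla_eM)\big|\le\sum_{e'}|\nabla_{e'}\bar M|,
\]
and these jumps have already been treated. Each $e'$ belongs to at most $2d$ edges, so \eqref{charge} follows.

\smallskip
\emph{Step 4: conclusion.} We have $M_0\le h$, so $\E[(\bar M_0)^2]\le CL^{-13}\theta_n$ by Proposition \ref{prop:traps}. From \eqref{charge}, \eqref{energy} and \eqref{budget},
\[
\E\big[(\bar M_t)^2\big]=\E\big[(\bar M_0)^2\big]+\E\langle\bar M\rangle_t\le\frac CL(\theta_n+\theta_n').
\]
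Moreover $0\le D_iM_t\le1$ and $\sum_i\E[D_iM_t]=\theta_n'$. By \eqref{high}, the same bound holds for $\E[M_t^2]$. Finally, $M_t$ has mean $\theta_n$ and vanishes if the infection is extinct at time $t$. Hence $\theta_n^2\le\theta_t\,\E[M_t^2]$, which concludes the proof.
\end{proof}

\subsection{Renormalization step}
We return to $\Z^d$. For fixed $t$ and $p$, the value of $\theta_t(p)$ on the torus converges to its value on $\Z^d$ as $N\to\infty$. Indeed, by the path bound \eqref{speed}, with high probability the infection stays in a large box until time $t$, and no particle from much farther away enters that box.

\begin{proposition}\label{prop:renorm}
Let $L$ be large, $m\ge L^{100}$ and $[q-L^{-1/3},q]\subset I$. Then
\[
\theta_m(q)<L^{-600d}\quad\Longrightarrow\quad\theta_{3Lm}(q-L^{-1/3})\le e^{-\sqrt L}.
\]
\end{proposition}

\begin{proof}
Set $q_-:=q-L^{-1/3}$. On every large enough torus, \eqref{hyp} holds for all $p\in[q_-,q-\delta]$, and it suffices to prove the conclusion there. We may assume that $\theta_{3Lm}(q_-)\ge e^{-L}$. For $p\ge q_-$, the inequality of arithmetic and geometric means then gives
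\[
\frac1L\sum_{j=1}^L\frac{\theta_{3jm}(p)}{\theta_{3(j-1)m}(p)}\ge\theta_{3Lm}(p)^{1/L}\ge e^{-1}.
\]
Let $\Theta:=\frac1L\sum_{j=1}^L\log\theta_{3jm}$, which is nonpositive. Averaging Proposition \ref{prop:diff} over $n=3jm$ shows that $\Theta'\ge cL$ on $[q_-,q-\delta]$. Therefore
\[
\log\theta_{3Lm}(q_-)\le\Theta(q_-)\le-cL\,(L^{-1/3}-\delta)\le-\sqrt L.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}\label{sub:end}
Choose $m_*\ge1$ with $\theta_{m_*}(q)<L^{-600d}$. For $k\ge0$ set
\[
L_k:=L^{2^k},\qquad m_k:=m_*L_k^{100},\qquad q_k:=q-\sum_{j<k}L_j^{-1/3}\ge q-2L^{-1/3}.
\]
We have $m_{k+1}\ge3L_km_k$ and, for $L$ large, $e^{-\sqrt{L_k}}<L_{k+1}^{-600d}$. So Proposition \ref{prop:renorm} applies inductively and gives $\theta_{m_{k+1}}(q_{k+1})\le e^{-\sqrt{L_k}}$ for all $k$. If $m_{k+1}\le t<m_{k+2}=m_*L_k^{400}$, we conclude that
\[
\theta_t(q-2L^{-1/3})\le\exp\big(-(t/m_*)^{1/800}\big).
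\]
This proves the proposition, and with it Theorem \ref{thm:I}.

\section{Proof of Theorem \ref{thm:II}}\label{sec:II}

The deduction of Theorem \ref{thm:I} from Proposition \ref{prop:diff} used only monotonicity and the approximation by tori. It is thus enough to prove that proposition for Model II, with $I\subset(0,\infty)$, and to justify the approximation. We keep the parameters of Section \ref{sec:aux} and we assume \eqref{hyp}.

A particle $w$ is now a trajectory together with its recovery marks. The particles form a Poisson process $\omega$ of intensity $p\nu$, where $\nu$ is the sum over $x\in\T$ of the laws of a particle started at $x$. We set $D_wF(\omega):=F(\omega+w)-F(\omega)$. The noise $T$ deletes each particle with probability $\delta$ and adds an independent Poisson process of intensity $\delta p\nu$.

We use the Mecke formula and the following facts \cite[Chapters 4 and 18--20]{LP}. The operator $T$ is self-adjoint, multiplies the $k$-th chaos by $(1-\delta)^k$, and satisfies $D_wT=(1-\delta)TD_w$. For bounded $F$,
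\[
\frac d{dp}\E[F]=\int\E[D_wF]\,\nu(dw),\qquad\sum_kk\|F_k\|^2=p\int\|D_wF\|^2\,\nu(dw).
\]
So \eqref{high} holds with an integral in place of the sum, and \eqref{schur} is unchanged. On functions of $\eta_v$, the noise acts in the same way for every $v$: It thins the particles and adds a Poisson($\delta p$) number at each site.

\subsection{The influence of one particle}

\begin{lemma}\label{lem:forgetII}
Consider finitely many particles, one of which is $w$, that are prescribed up to time $v$ and evolve independently afterwards. Add an independent Poisson process $\omega'$ of intensity $b\nu$. Let $\Phi$ be increasing with values in $[0,1]$, and let $1\le\ell\le s$ be an integer. Let $A_{w'}$ be the decrease of $\Phi(\zeta_{v+\ell})$ when the particle $w'$ is removed at time $v+\ell$. Then $\E[A_w]\le Cb^{-1/2}\ell^{-1/4}$.
\end{lemma}

\begin{proof}
Let $a(w')$ be the number of $k\in\{0,\dots,\ell-1\}$ such that $w'$ and $w$ share a site at time $v+k$. Set $\cN:=\sum_{w'\in\omega'}a(w')$. Given the particles outside $\omega'$, the variable $\cN$ has mean $b\ell$. Its variance is $b\int a^2d\nu\le Cb\ell^{3/2}$, by the heat kernel bound \eqref{heat}.

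When two particles share a site, exchanging their futures preserves both the law of the system and the configuration at all times. Hence $\E[A_w\cN]=\E[\sum_{w'\in\omega'}a(w')A_{w'}]$. Write $F(\omega'):=\Phi(\zeta_{v+\ell})$. By monotonicity, $A_{w'}\le F(\omega')-F(\omega'-w')$. The Mecke formula then gives $\E[A_w\cN]\le\E[F\cdot(\cN-b\ell)]$. Therefore
\[
b\ell\,\E[A_w]\le\E[A_w\cN]+\E|\cN-b\ell|\le2\,\E|\cN-b\ell|\le Cb^{1/2}\ell^{3/4}.\qedhere
\]
\end{proof}

\subsection{Traps}
We define $u$, $U$ and traps as before. Let $\eta^+$ be $\eta$ with one more particle at the origin. Now $h(\eta)$ is the probability of surviving until time $2m$ from $\eta^+$, with only the origin infected. Set $\chi(\eta):=1+\sum_{|y|\le1}\eta(y)$.

\begin{proposition}\label{prop:trapsII}
Fix $v\ge0$ and $x\in\T$, and write $\eta:=\tau_x\eta_v$. If $G$ is a function of $\omega$ with $0\le G\le\chi(\eta)h(\eta)$, then $\|T^2G\|^2\le CL^{-13}\,\E[G]$.
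\end{proposition}

\begin{proof}
We first extend Lemma \ref{lem:unstable}. Let $D_y$ be the increment due to one more particle at $y$. Lemma \ref{lem:forgetII}, with no infected particle, gives $0\le TD_yP_su\le CL^{-23}$, so \eqref{DU} holds. Let $T_+$ keep each particle with probability $1-\delta+c\delta^2$ and add at each site a Poisson number of mean $\delta p(1+c\delta)$. Its invariant density is $p(1+c\delta)/(1-c\delta)$, which is at most $p+\delta$ for $c$ small. The mean $u_+$ of $U$ at this density is again at most $L^{-15}$.

The series $U_*$ converges, because $|T_+^kU-u_+|\le(1-\delta/2)^k(\sum_y\eta(y)+C|\T|)$, and it satisfies \eqref{Ustar}. Claim \ref{cl:exp} extends to Poisson variables by binomial approximation. Applying it with $z=c\delta^2$, we obtain Lemma \ref{lem:unstable} as in Subsection \ref{sub:unstable}.

\smallskip
We next deal with large occupation numbers. Let
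\[
\Psi_1(\eta):=\sum_ye^{\eta(y)-\sqrt{|y|}},\qquad H:=\{\Psi_1>e^{L^2}\}.
\]
We have $Te^{\eta(y)}=(\delta+(1-\delta)e)^{\eta(y)}e^{\delta p(e-1)}\le Ce^{(1-\delta/2)\eta(y)}$. H\"older's inequality then gives $T\Psi_1\le C\Psi_1^{1-\delta/2}$. Also $G\le\chi\le C(1+\log\Psi_1)$. By \eqref{schur},
\begin{equation}\label{dense}
\|T^2(G\1_H)\|^2\le\E\big[G\1_H\,\chi\,T\Psi_1/\Psi_1\big]\le CL^2e^{-L/2}\,\E[G].
\end{equation}

Outside $H$ we have $\eta(y)\le L^2+\sqrt{|y|}$ for all $y$. Start the particles from $\eta^+$. Up to time $s$, the mean occupation of a site in or next to $B$ is at most $Cs^{5/2}$. So the number of particles that visit a given site of $B$ by time $s$ is a sum of independent indicators with mean at most $Cs^{7/2}$. By Chernoff's bound, all these numbers are at most $Cs^{7/2}$, with a larger $C$, outside an event of probability $e^{-s}$.

As long as the occupation numbers in $B$ obey this bound, each edge starting in $B$ is crossed at rate at most $K=Cs^{7/2}$. By \eqref{speed}, the infection leaves $B$ by time $s$ with probability at most $2e^{-s}$. Hence
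\[
G\1_{H^c}\le CL^2\big(2e^{-s}+P_su(\eta^+)\big),\qquad T(G\1_{H^c})\le CL^2\big(U(\eta)+CL^{-23}\big).
\]
The last function is at most $CL^{-13}$ on good configurations and at most $CL^2$ on traps. Splitting it as in Subsection \ref{sub:prop}, we get
\[
\|T^2(G\1_{H^c})\|^2\le C(L^{-13}+L^2e^{-L})\,\E[G].
\]
Together with \eqref{dense}, this proves the proposition.
\end{proof}

Note that $\P(H)\le Ce^{-L^2}$, uniformly in $N$ and also on $\Z^d$. Taking $L$ arbitrarily large, the above bound on leaving $B$ justifies the approximation by tori as in Model I.

\subsection{The differential inequality}
We define $V$, $M$, $t$ and the bars as in the proof of Proposition \ref{prop:diff}. The events $e$ are now the jumps and the marks of the particles. Let $w$ be an extra particle started at $x$, independent of $\omega$ and not affected by $T$. Let $\zeta^w_v$ be the configuration produced by $\omega+w$, and let $\zeta_v^{(w)}$ be the same configuration with $w$ removed. Set
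\[
W^x_v:=V_v(\zeta^w_v)-V_v(\zeta^{(w)}_v).
\]
Then $W_0^x=D_wM_0$, so $\sum_x\E[W^x_0]=\theta_n'$.

The process $\zeta^{(w)}$ follows the rules of Model II, except that an infected $w$ may cause one more site to be infected. With $X$ the position of $w$, this can happen in three ways:
\begin{itemize}
\item[(a)] $w$ jumps to a neighbor $y$, at rate $\gamma$;
\item[(b)] another particle jumps to $X$, at rate at most $\gamma\chi(\tau_X\eta_v)$;
\item[(c)] the only other particle at $X$ receives a mark and is not cured, at rate at most $1$.
\end{itemize}
By additivity and monotonicity, the gain in $V_v$ is some $g_y\in[0,h(\tau_y\eta_v)]$ in case (a), and it lies in $[0,h(\tau_X\eta_v)]$ in the other cases. Let $K^x_v$ be the sum of the gains times their rates. Then $W^x+\int K^x$ is a martingale.

Let $\cF_v$ be generated by $\omega$ and $w$ up to time $v$. A barred process is the conditional expectation, given $\cF_v$, of the same process built from the noisy copy of $\omega$. Since particles evolve independently, $\bar M$ and $\bar W{}^x+\int\bar K{}^x$ are martingales too. Proposition \ref{prop:trapsII}, applied for fixed $w$, gives \eqref{Ksmall}. Lemma \ref{lem:forgetII}, with $\omega'$ the particles added by $T^2$, gives \eqref{Wsmall}. So Step 2 applies unchanged and proves \eqref{energy} for $W^x$.

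It remains to replace Step 3. We have $\bar M(\omega+w)=\bar M(\omega)+(1-\delta)^2T^2D_wM(\omega)$. At a jump or a mark of $w$, only the last term jumps. The jump of $D_wM$ is then that of $W^x$, plus $g_y$ if $w$ jumps to $y$. By the Mecke formula,
\[
\E\langle\bar M\rangle_t\le2p\sum_x\Big(\E\langle\bar W{}^x\rangle_t+\gamma\,\E\int_0^t\sum_{y\sim X}(T^2g_y)^2\,dv\Big)\le\frac CL\,\theta_n'.
\]
The last inequality uses \eqref{energy}, Proposition \ref{prop:trapsII} and $\gamma\sum_yg_y\le K^x$. Since $M_0\le h(\eta_0)$, Step 4 now proves Proposition \ref{prop:diff} for Model II. This completes the proof of Theorem \ref{thm:II}.

\appendix
\section{}

\subsection{Proof of Claim \ref{cl:meet}}\label{app:meet}
Let $\mathsf p_t$ be the transition kernel of the walk on $\T$ that jumps to each neighbor at rate $\gamma$. The one-dimensional heat kernel bound, applied to one coordinate, gives
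\begin{equation}\label{heat}
\max_{x,y}\mathsf p_t(x,y)\le C(1+t)^{-1/2}\qquad\text{for }t\le N.
\end{equation}
By Liggett's inequality \cite[Chapter VIII, Proposition 1.7]{L}, two labels started at $x\ne y$ both lie in a set $A$ at time $t$ with probability at most $\mathsf p_t(x,A)\,\mathsf p_t(y,A)$. For $k<k'$, apply this from time $k$ to the labels $i$ and $j(k)$, with $t=k'-k$ and $A=\{z,z+e_1\}$. Summing over $z$ bounds the probability in the claim by $4\max\mathsf p_t$.

\subsection{Proof of Claim \ref{cl:exp}}\label{app:exp}
Fix all coordinates but the first. Let $F_0$ be the value of $F$ when the first coordinate is $0$, and let $D:=D_1F\in[0,z]$. Since $e^D-1\le(1+z)D$, the average of $e^F$ over the first coordinate is
\[
e^{F_0}\big(1+\pi_1(e^D-1)\big)\le\exp(F_0+\pi_1^+D).
\]
The exponent is the average of $F$ over that coordinate under $\E^+$. Its increments in the other coordinates again lie in $[0,z]$, and the claim follows by induction.

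\end{document}
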